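\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\numberwithin{lemma}{subsection}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\Sc}{\mathcal H}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\cyc}{cyc}

\title{Two-Sided Random Matching Markets:\\ Exact Equivalence of the Finite and Continuum Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Random matching markets with general preferences are usually studied through the continuum model of Azevedo and Leshno, which approximates a finite market when schools are large.

We show that the finite market is \emph{exactly} a continuum market with random capacities. Draw a Poisson number of students from any distribution of preferences and scores without ties. The cutoffs of school-proposing deferred acceptance have the same joint law as the continuum cutoffs, once each capacity $C_h$ is replaced by an independent Gamma variable of shape $C_h$. The same cutoffs give the exact assignment probabilities of student-proposing deferred acceptance. For a fixed number of students, at least the number of seats, the capacities are Dirichlet instead.

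The key observation is that inclusion-exclusion over rotations produces the Jacobian determinant of demand. It also gives the output distributions of both procedures for arbitrary independent students, a maximal domain on which the two are ex-ante equivalent, exact formulas for the expected size of the core, and the limit law of the lattice of stable matchings as schools grow.
\end{abstract}

\section{Introduction}

In a school choice market, students rank schools, and each school fills a limited number of seats according to scores. Gale and Shapley \cite{GS} gave two deferred acceptance (DA) procedures, student-proposing and school-proposing, which find the two extreme stable matchings. When the input is random, three questions arise. What is the distribution of the outcome? When is it the same for both procedures? How large is the set of stable matchings, also called the core?

Exact answers are known for special distributions. Knuth \cite{Knuth} and Pittel \cite{Pittel} studied an integral formula for uniform preferences. Mauras \cite{Mauras} extended it to one-to-one markets with symmetric exponential utilities, and proved that the two procedures are then \emph{ex-ante equivalent}: they have the same output distribution.

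For general distributions, the existing answers are approximations. Azevedo and Leshno \cite{AL} replace the students by a continuum and describe a stable matching by one cutoff per school. Their model is the limit of finite markets whose capacities grow, and it has become a standard tool (see \cite{PG,CLP} for recent uses). To capture the randomness of cutoffs at small schools, Arnosti \cite{Arnosti} proposed a model in which demand is Poisson and admissions are independent across schools, and found close agreement with simulations. The core is known to be small in several asymptotic regimes \cite{IM,KP,AKL,AL}.

We show that no approximation is needed. All the randomness of the finite market's cutoffs can be moved from the students to the capacities:
\[
\text{random students, capacities }C_h
\quad\longleftrightarrow\quad
\text{continuum of students, capacities }\mathrm{Gamma}(C_h).
\]
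To our knowledge this identity is new. Two features set it apart from earlier results.
\begin{itemize}
\item It is an equality in law, for any number of schools and any capacities, including one seat per school. It gives the joint law of all the cutoffs.
\item A student's preferences and scores can be arbitrarily correlated, and lists can be incomplete. The law of the random capacities does not depend on any of this.
\end{itemize}

This identity is our main contribution (Theorem~\ref{thm:main} in Section~\ref{sec:main}, with a special case in Section~\ref{sec:example}). Its proof also addresses the other two questions. In Section~\ref{sec:equiv} we compute the output distributions of both procedures, and show that ex-ante equivalence follows from Slutsky symmetry of demand, a condition that cannot be enlarged (Theorems~\ref{thm:det} and~\ref{thm:slutsky}). In Section~\ref{sec:core} we compute the expected size of the core. We also show that, as schools grow, the \emph{number} of students with several stable assignments has an explicit limit law (Theorems~\ref{thm:core} and~\ref{thm:limit}). Section~\ref{sec:previous} collects earlier results, and Section~\ref{sec:input} defines the model.

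\section{Motivating special case}
\label{sec:example}

We begin with the classical marriage market, in which every school has one seat.

\begin{definition}[Sampled marriage market]
There are $N$ students and $N$ schools with one seat each. Each student has a complete preference list and a score at every school. Students are drawn independently from a common distribution, under which each score has a bounded density.
\end{definition}

Suppose that each school $h$ admits everybody whose score is at least $p_h$. Let $D_h(p)$ be the probability that a new student then chooses $h$. After running school-proposing DA, let $\kappa_h$ be the score of the student assigned to $h$.

Take $N=2$, with uniform lists and independent uniform scores in $[0,1]$. Then
\[
D_1(p)=\tfrac12(1-p_1)(1+p_2),\qquad D_2(p)=\tfrac12(1-p_2)(1+p_1).
\]
Fix one of the two matchings, and condition on the scores $p_1,p_2$ of its pairs. It is stable with probability $(1+p_1)(1+p_2)/4$. With probability $(1-p_1)(1-p_2)/4$ it is stable but the schools would gain by exchanging their students. Hence $\kappa$ has density
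\[
2\cdot\frac{(1+p_1)(1+p_2)-(1-p_1)(1-p_2)}4 .
\]
The fraction is the Jacobian determinant of $(D_1,D_2)$. Therefore $(D_1(\kappa),D_2(\kappa))$ is uniform on a triangle. This conclusion depends neither on the size of the market nor on the distribution.

\begin{theorem}
\label{thm:special}
In every sampled marriage market, $(D_1(\kappa),\dots,D_N(\kappa))$ is uniformly distributed on the simplex $\{d\ge0:\ d_1+\dots+d_N\le1\}$.
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm:main} with $N$ students and unit capacities. The random capacity vector $G$ is uniform on the simplex. Every school is matched, so all cutoffs are positive, and market clearing says that demand equals $G$.
\end{proof}

\section{Previous Results}
\label{sec:previous}

This section fixes notation and recalls the structure of stable matchings. The two lemmas are classical. We include short proofs, because we need them in terms of cutoffs.

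\subsection{Stable matchings and cutoffs}
\label{sec:cutoffs}

Let $\Sc$ be a finite set of schools, with integer capacities $C_h\ge1$ and $S=\sum_hC_h$ seats in total. The set of \emph{options} is $\Sc_0=\Sc\cup\{\emptyset\}$, where $\emptyset$ means being unassigned. The \emph{type} of a student consists of a strict order on $\Sc_0$ and a score $s_h>0$ at each school. In a finite market, the scores at any one school are distinct.

A \emph{matching} $\mu$ assigns each student $i$ an option $\mu(i)$ and respects capacities. We write $\mu(h)$ for the set of students at $h$. A student \emph{desires} the options that she prefers to her own. The matching is \emph{stable} if nobody desires $\emptyset$, a school with an empty seat, or a school holding a student with a lower score.

Given cutoffs $p\in[0,\infty)^\Sc$, a student can \emph{afford} $\emptyset$ and every school with $s_h\ge p_h$. She \emph{demands} her favourite affordable option. If this is a school, her \emph{fallback} is her second favourite affordable option.

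The \emph{marginal student} of a full school is its student with the lowest score. Let $\kappa_h(\mu)$ be that score, and let $\kappa_h(\mu)=0$ if $h$ is not full. Then $\mu$ is stable if and only if each student $i$ demands $\mu(i)$ at $\kappa(\mu)$. In particular, a stable matching is determined by its cutoffs.

We use the following facts \cite{RS,AL}. School-proposing DA outputs the \emph{school-optimal} stable matching, whose cutoffs are the largest in every coordinate. Student-proposing DA outputs the \emph{student-optimal} one, whose cutoffs are the smallest, and no student gains by misreporting her list to it. The same students are unassigned in all stable matchings.

In the \emph{continuum model} \cite{AL}, the students form a finite measure $\eta$ on types, and $D_g(p)$ is the mass that demands $g$ at $p$. The vector $p$ \emph{clears} the real capacities $c\in(0,\infty)^\Sc$ if
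\[
D_h(p)\le c_h\quad\text{for all }h\in\Sc,\qquad\text{with equality whenever }p_h>0 .
\]
If $D$ is continuous, such a vector exists. Indeed, minimize $\sum_hp_h$ over the nonempty closed set where no demand exceeds capacity. A positive cutoff with slack could be lowered, since this does not increase the demand for other schools.

\subsection{Lattice of stable matchings}

\begin{lemma}
\label{lem:compare}
Let $p,p'$ be cutoff vectors and $A=\{h:p_h<p'_h\}$.
\begin{enumerate}
\item A student who demands a school of $A$ at $p'$ also demands a school of $A$ at $p$.
\item Suppose that $p,p'$ are the cutoffs of stable matchings $\mu,\mu'$. Then the schools of $A$ are full in both, and together they hold the same students in both. Moreover, $\max(p,p')$ is the cutoff vector of a stable matching that contains all pairs common to $\mu$ and $\mu'$.
\end{enumerate}
\end{lemma}

\begin{proof}
From $p'$ to $p$, the student's choice stays affordable and no option outside $A$ becomes affordable. This proves the first item. The schools of $A$ have $p'_h>0$, so they are full in $\mu'$. Their students are assigned to $A$ in $\mu$, where they take all the seats. The same holds for $B=\{h:p_h>p'_h\}$. The remaining students demand the same option at $p$ and $p'$. At $\max(p,p')$, the students of $A$ choose as in $\mu'$, those of $B$ as in $\mu$, and the others as in both.
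\end{proof}

A \emph{pointer map} on $F\subseteq\Sc$ is a map $a:F\to\Sc_0$ with $a(h)\ne h$. Its cycles are disjoint. A stable matching $\mu$ defines two pointer maps on its set of full schools.
\begin{itemize}
\item The option $a_\mu(h)$ is the fallback, at $\kappa(\mu)$, of the marginal student of $h$.
\item The option $b_\mu(h)$ is the assignment of the \emph{runner-up} of $h$, the highest-scoring student who desires $h$. If nobody desires $h$, then $b_\mu(h)=\emptyset$.
\end{itemize}
Their cycles are the rotations exposed in $\mu$ \cite{GI}. The cycles of $b_\mu$ are also known as stable improvement cycles \cite{EE}.

\begin{lemma}
\label{lem:cycles}
Let $\mu$ be a stable matching with cutoffs $\kappa$.
\begin{enumerate}
\item Moving the marginal students along a cycle of $a_\mu$ gives a stable matching. Its cutoffs are higher on the cycle and unchanged elsewhere. If another stable matching has cutoffs $\kappa'\ge\kappa$, then $\{h:\kappa'_h>\kappa_h\}$ contains a cycle of $a_\mu$.
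\item Giving each school on a cycle of $b_\mu$ its runner-up gives a stable matching. Its cutoffs are the runner-up scores on the cycle and are unchanged elsewhere. If another stable matching has cutoffs $\kappa'\le\kappa$, then some cycle of $b_\mu$ gives cutoffs that are still at least $\kappa'$.
\end{enumerate}
In particular, $\mu$ is school-optimal if and only if $a_\mu$ is acyclic, and student-optimal if and only if $b_\mu$ is acyclic.
\end{lemma}

\begin{proof}
Raise the cutoffs slightly on a cycle of $a_\mu$, or lower them to the runner-up scores on a cycle of $b_\mu$. Only the stated students change their demand, and each school on the cycle loses one student and gains one. The result is therefore stable.

Let $\kappa'\ge\kappa$ and $A=\{h:\kappa'_h>\kappa_h\}$. The marginal student of $h\in A$ cannot afford $h$ at $\kappa'$. If $a_\mu(h)$ were outside $A$, she would demand it at $\kappa'$, contrary to Lemma~\ref{lem:compare}. So $a_\mu$ maps $A$ into itself.

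Let $\kappa'\le\kappa$ and $A=\{h:\kappa'_h<\kappa_h\}$. For $h\in A$, the student with score $\kappa'_h$ desires $h$ in $\mu$. So the runner-up of $h$ has score at least $\kappa'_h$. Her assignment then differs between the two matchings, which forces $b_\mu(h)\in A$. So $b_\mu$ has a cycle in $A$, and this cycle has the required property.
\end{proof}

\subsection{Inclusion-exclusion and Gamma laws}

For a permutation $\sigma$ of $F$, let $\cyc(\sigma)$ count its cycles of length at least two. Write $\sigma\subseteq a$ if $\sigma(h)=a(h)$ for every $h$ moved by $\sigma$. Such a permutation is a choice of some of the cycles of $a$, so
\begin{equation}
\label{eq:ie}
\one\{a\text{ is acyclic}\}=\sum_{\sigma\subseteq a}(-1)^{\cyc(\sigma)} .
\end{equation}
A matrix $M$ with nonnegative diagonal entries and nonpositive off-diagonal entries satisfies
\begin{equation}
\label{eq:det}
\det M=\sum_\sigma(-1)^{\cyc(\sigma)}\prod_h|M(h,\sigma(h))| .
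\end{equation}
Take weights $\alpha(h,g)\ge0$. Set $J(h,g)=-\alpha(h,g)$ for $g\ne h$ and $J(h,h)=\sum_{g\in\Sc_0\setminus\{h\}}\alpha(h,g)$, and let $J_F$ be the restriction of $J$ to $F\times F$. Together, \eqref{eq:ie} and \eqref{eq:det} give the matrix-tree theorem:
\begin{equation}
\label{eq:tree}
\sum_{a\text{ acyclic on }F}\ \prod_{h\in F}\alpha(h,a(h))=\det J_F .
\end{equation}

Two steps of our argument come from earlier work. Conditioning on the values of matched pairs underlies the Knuth--Pittel formula \cite{Knuth,Pittel}. Inclusion-exclusion over rotations was used by Mertens \cite{Mertens} and Mauras \cite{Mauras}. We condition on the schools' side only, which is what turns the alternating sum into a Jacobian.

Distribution-free Dirichlet and Gamma laws are known in other settings, such as Tukey's statistically equivalent blocks \cite{Tukey} and the results of M{\o}ller and Zuyev on Poisson processes \cite{MZ}. The refined index of unique sink orientations \cite{GMR} is a combinatorial relative. We do not use these results.

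\section{Input Model}
\label{sec:input}

Subsection~\ref{sec:indep} gives the general model. The two subsections after it describe the special cases used for the main theorem and for ex-ante equivalence.

\subsection{Independent students}
\label{sec:indep}

\begin{definition}[Independent market]
There are finitely many students, with independent types. The score $s_{ih}$ of student $i$ at school $h$ has a bounded density $f_{ih}$.
\end{definition}

No joint density is assumed, so all schools may use the same lottery number. The bounded density is only a normalization. If scores have no atoms, replace each by its percentile under the average law of the scores at that school. This makes the densities bounded, and almost surely preserves all rankings.

Let $D_{ig}(p)$ be the probability that $i$ demands $g$ at $p$. Her \emph{switching rate} from $h$ to $g$ is
\[
\alpha_i(h,g;p)=f_{ih}(p_h)\cdot\P[\,i\text{ demands }h\text{ with fallback }g\text{ at }p\mid s_{ih}=p_h\,].
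\]
Let $J_i$ be built from $\alpha_i$ as in \eqref{eq:tree}. We often omit the argument $p$. For $F\subseteq\Sc$, let $\Omega_F$ be the set of cutoff vectors that are positive exactly on $F$. It carries Lebesgue measure in the coordinates of $F$, which is a unit mass when $F$ is empty.

\begin{lemma}
\label{lem:jacobian}
The functions $D_{ig}$ are Lipschitz. For $h,g\in F$, we have $J_i(h,g)=-\partial D_{ig}/\partial p_h$ almost everywhere on $\Omega_F$.
\end{lemma}

\begin{proof}
Fix all cutoffs except $p_h$. For $g\neq h$, let $E_g$ be the event that $g$ is the student's favourite affordable option other than $h$, and that she prefers $h$ to $g$. This event does not depend on $p_h$. When $p_h$ rises from $x$ to $y$, her demand changes exactly if $s_{ih}\in[x,y)$ and some $E_g$ holds. She then moves from $h$ to $g$. This has probability $\int_x^y\alpha_i(h,g)\dd p_h$, and $\alpha_i$ is bounded.
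\end{proof}

\subsection{Sampled markets}

Let $\eta$ be a finite measure on types, under which each score has a bounded density. Define $D$, $\alpha$ and $J$ as above, with $\eta$ in place of the law of student $i$.

\begin{definition}[Sampled market and random capacities]
\label{def:sampled}
A \emph{sampled market} is one of the following. Each comes with a random vector $G\in(0,\infty)^\Sc$. The variables $\Gamma_h$ are independent, with Gamma distribution of shape $C_h$ and scale $1$.
\begin{itemize}
\item \emph{Poisson market.} The students form a Poisson process of intensity $\eta$. We set $G_h=\Gamma_h$.
\item \emph{Fixed-size market.} The measure $\eta$ is a probability, and there are $n\ge S$ independent students of law $\eta$. We set $G_h=\Gamma_h/(\Gamma_0+\sum_{g\in\Sc}\Gamma_g)$, where $\Gamma_0$ is an independent Gamma variable of shape $n+1-S$.
\end{itemize}
\end{definition}

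Let $\gamma$ be the density of $G$. For $F\subseteq\Sc$ and $d\in[0,\infty)^\Sc$, define
\[
w_F(d)=\int_{\{x_h\ge d_h\text{ for all }h\notin F\}}\gamma(d_F,x)\dd x .
\]

\subsection{Symmetric demand}

\begin{definition}[Slutsky symmetry]
Student $i$ is \emph{symmetric} if $\partial D_{ig}/\partial p_h=\partial D_{ih}/\partial p_g$ almost everywhere on $\Omega_\Sc$, for all schools $h,g$.
\end{definition}

The equality then holds almost everywhere on each $\Omega_F$ with $h,g\in F$. Indeed, by Green's formula it says that $D_{ih}\dd p_h+D_{ig}\dd p_g$ has integral zero around rectangles in the coordinates $(p_h,p_g)$. By continuity this extends to all values of the other coordinates, including zero.

\begin{definition}[Uniformly split surplus]
\label{def:split}
Fix any surpluses $R_{ih}\ge0$, and let the $\xi_{ih}$ be independent and uniform on $(0,1)$. If $R_{ih}>0$, student $i$ has score $\xi_{ih}R_{ih}$ at $h$ and utility $(1-\xi_{ih})R_{ih}$ for $h$. The option $\emptyset$ has utility $0$. If $R_{ih}=0$, she ranks $h$ below $\emptyset$ and has score $\xi_{ih}$.
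\end{definition}

\begin{lemma}
\label{lem:split}
With uniformly split surplus, every student is symmetric.
\end{lemma}

\begin{proof}
Drop the index $i$. If $R_hR_g=0$, both switching rates between $h$ and $g$ vanish. Otherwise, integrating over the utility $u$ of $g$ gives
\[
\alpha(h,g)=\frac1{R_hR_g}\int_0^{\min(R_h-p_h,\,R_g-p_g)_+}\prod_{k\ne h,g:\ R_k>0}\Big(1-\frac{(R_k-p_k-u)_+}{R_k}\Big)\dd u ,
\]
which is symmetric in $h$ and $g$.
\end{proof}

\section{Main Theorem}
\label{sec:main}

We now state the main result and deduce it from three steps, one per subsection. The first computes the density of stable matchings with given cutoffs and pointers. The second changes variables from cutoffs to demands. The third passes from one procedure to the other.

\begin{theorem}
\label{thm:main}
Consider a sampled market, and let $G$ be its random capacity vector. Almost surely, exactly one vector $p(G)$ clears $G$ in the continuum market $\eta$. Moreover:
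\begin{enumerate}
\item The cutoff vector of school-proposing DA has the same law as $p(G)$.
\item If a student of any fixed type $\theta$ joins the market, student-proposing DA assigns her to $g$ with probability $\P[\theta\text{ demands }g\text{ at }p(G)]$.
\item The highest score rejected by school $h$ in student-proposing DA (zero if there is none) has the same law as $p_h(G^{+h})$. Here $G^{+h}$ is the random capacity vector of the market with one more seat at $h$. In the fixed-size case, this item assumes $n\ge S+1$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\kappa$ be the cutoffs of the school-optimal matching, and let $\varphi\ge0$ be measurable. By Lemma~\ref{lem:cycles}, this is the only stable matching for which $a_\mu$ is acyclic. Summing Lemma~\ref{lem:density} over acyclic pointer maps and using \eqref{eq:tree} gives
\begin{equation}
\label{eq:law}
\E[\varphi(\kappa)]=\sum_{F\subseteq\Sc}\int_{\Omega_F}\varphi(p)\,w_F(D(p))\,\det J_F(p)\dd p .
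\end{equation}
By Lemma~\ref{lem:area}, the right-hand side equals $\E\big[\sum_{p\text{ clears }G}\varphi(p)\big]$.

Taking $\varphi=1$, the expected number of vectors that clear $G$ is $1$. There is always at least one, so almost surely there is exactly one. Hence $\E[\varphi(\kappa)]=\E[\varphi(p(G))]$, which is the first item. The other two follow from it and from Lemma~\ref{lem:students}.
\end{proof}

The theorem transfers welfare comparisons from the continuum to finite markets. For a bounded measurable payoff $u(\theta,g)$, let $U(c)$ be the $\eta$-integral of the payoff when every type receives its demand at $p(c)$.

\begin{corollary}
The expected total payoff of student-proposing DA is $\E[U(G)]$ in a Poisson market. With $n+1$ independent students, where $n\ge S$, it is $(n+1)\,\E[U(G)]$, with $G$ defined for size $n$.
\end{corollary}

\begin{proof}
Integrate the second item of Theorem~\ref{thm:main} over $\theta$. In the Poisson case, the other students seen by a given student again form a Poisson process of intensity $\eta$.
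\end{proof}

The law of $G$ does not depend on $\eta$. So if one scoring rule gives a higher payoff than another in the continuum for all capacities, it does so in expectation in all these finite markets. As another example, suppose that all schools use one lottery number, independent of preferences. Then DA is random priority, and the continuum allocation is the probabilistic serial rule. Che and Kojima \cite{CK} proved that these mechanisms are asymptotically equivalent. In a sampled market, the assignment probabilities of the first are exactly those of the second, averaged over $G$.

\subsection{Density of stable matchings}

\begin{lemma}
\label{lem:pin}
In an independent market, fix a matching $\mu$ whose set of full schools is $F$. Fix a student $i_h\in\mu(h)$ for each $h\in F$, and a pointer map $a$ on $F$. Let $\mathcal E$ be the event that $\mu$ is stable, with marginal students $i_h$ and $a_\mu=a$. For measurable $\varphi\ge0$,
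\[
\E[\varphi(\kappa(\mu))\one_{\mathcal E}]=\int_{\Omega_F}\varphi(p)\prod_{h\in F}\alpha_{i_h}(h,a(h);p)\prod_{\text{other }i}D_{i,\mu(i)}(p)\dd p .
\]
Given $\mathcal E$ and $\kappa(\mu)=p$, the types are independent. Student $i_h$ is conditioned to have score $p_h$, demand $h$ and fallback $a(h)$. Any other student $i$ is conditioned to demand $\mu(i)$ at $p$.
\end{lemma}

\begin{proof}
Put $p_h=s_{i_h,h}$ for $h\in F$, and $p_h=0$ otherwise. The event $\mathcal E$ holds exactly when, at $p$, each $i_h$ demands $h$ with fallback $a(h)$ and every other student $i$ demands $\mu(i)$. In that case $p=\kappa(\mu)$. The students $i_h$ are distinct, so $p$ has density $\prod_{h\in F}f_{i_h,h}(p_h)$. Given $p$, the types are independent and there is one condition on each. Both claims follow.
\end{proof}

\begin{lemma}
\label{lem:density}
In a sampled market, let $\mathcal S(F,a)$ be the set of stable matchings with set of full schools $F$ and $a_\mu=a$. For measurable $\varphi\ge0$,
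\[
\E\Big[\sum_{\mu\in\mathcal S(F,a)}\varphi(\kappa(\mu))\Big]=\int_{\Omega_F}\varphi(p)\,w_F(D(p))\prod_{h\in F}\alpha(h,a(h);p)\dd p .
\]
\end{lemma}

\begin{proof}
First take any number $n$ of independent students with a common law. Sum Lemma~\ref{lem:pin} over matchings and marginal students. Group the terms by the enrolments $k_h<C_h$ of the schools outside $F$, and let $r=n-\sum_{h\in F}C_h-\sum_{h\notin F}k_h$. We obtain the stated formula with $w_F(d)$ replaced by
\begin{equation}
\label{eq:multi}
n!\prod_{h\in F}\frac{d_h^{C_h-1}}{(C_h-1)!}\ \sum_{k:\ r\ge0}\ \frac{d_\emptyset^{\,r}}{r!}\prod_{h\notin F}\frac{d_h^{k_h}}{k_h!},
\qquad d_\emptyset=1-\sum_{h\in\Sc}d_h .
\end{equation}

In a fixed-size market, $G$ has the Dirichlet density
\[
\gamma(x)=n!\,\frac{(1-\sum_hx_h)^{n-S}}{(n-S)!}\prod_{h\in\Sc}\frac{x_h^{C_h-1}}{(C_h-1)!}
\]
on the simplex. Integration by parts gives
\[
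\int_d^b\frac{x^{C-1}}{(C-1)!}\frac{(b-x)^m}{m!}\dd x=\sum_{k<C}\frac{d^k}{k!}\frac{(b-d)^{m+C-k}}{(m+C-k)!}.
\]
Applying this once for each $h\notin F$ shows that $w_F(d)$ equals \eqref{eq:multi}.

In a Poisson market, let $\lambda$ be the total mass of $\eta$. Apply \eqref{eq:multi} to $\eta/\lambda$, multiply by $e^{-\lambda}\lambda^n/n!$ and sum over $n$. The factor $\lambda^n$ turns the demands and switching rates of $\eta/\lambda$ into those of $\eta$. The sum over $r$ gives $e^{d_\emptyset}$, where now $d_\emptyset=\lambda-\sum_hd_h$. The weight becomes
\[
\prod_{h\in F}e^{-d_h}\frac{d_h^{C_h-1}}{(C_h-1)!}\ \prod_{h\notin F}\ \sum_{k<C_h}e^{-d_h}\frac{d_h^k}{k!}.
\]
The factor for $h\in F$ is the density of $\Gamma_h$ at $d_h$, and the factor for $h\notin F$ is $\P[\Gamma_h\ge d_h]$. So this is $w_F(d)$.
\end{proof}

\subsection{From cutoffs to demands}

We use the area formula \cite[Section 3.3]{EG}. If $\Phi$ is a Lipschitz map from an open subset of $\mathbb R^m$ to $\mathbb R^m$, and $v\ge0$ is measurable, then
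\[
\int v(z)\,|\det\Phi'(z)|\dd z=\int\sum_{z\in\Phi^{-1}(y)}v(z)\dd y .
\]
The map need not be injective.

\begin{lemma}
\label{lem:area}
For each $F\subseteq\Sc$ and measurable $\varphi\ge0$,
\[
\int_{\Omega_F}\varphi(p)\,w_F(D(p))\det J_F(p)\dd p=\E\Big[\sum_{p\in\Omega_F:\ p\text{ clears }G}\varphi(p)\Big].
\]
\end{lemma}

\begin{proof}
For $p\in\Omega_F$ and $x\in(0,\infty)^{\Sc\setminus F}$, let $\Phi(p,x)=(D_F(p),x)$. By Lemma~\ref{lem:jacobian}, the map $\Phi$ is Lipschitz and $|\det\Phi'|=|\det J_F|$ almost everywhere. By \eqref{eq:tree}, $\det J_F\ge0$. Apply the area formula to
\[
v(p,x)=\varphi(p)\,\gamma(\Phi(p,x))\,\one\{D_h(p)\le x_h\text{ for all }h\notin F\}.
\]
On the left, integrating over $x$ produces $w_F(D(p))$. On the right, the preimages of $y$ that satisfy the indicator are exactly the vectors $p\in\Omega_F$ that clear $y$. Each has weight $\varphi(p)\gamma(y)$.
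\end{proof}

\subsection{From schools to students}

The last step is deterministic. Its first item is the description of a student's menu due to Gonczarowski, Heffetz and Thomas \cite{GHT}.

\begin{lemma}
\label{lem:students}
Consider a finite market with school-optimal cutoffs $\kappa$.
\begin{enumerate}
\item If a student $\theta$ joins without creating ties, student-proposing DA gives her the option that she demands at $\kappa$.
\item Let $r_h$ be the highest score rejected by $h$ in student-proposing DA, or zero if there is none. Let $\kappa^+$ be the school-optimal cutoffs after adding one seat at $h$. Then $r_h=\kappa^+_h$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first item, let $\kappa'$ be the student-optimal cutoffs after $\theta$ joins. Suppose that she gets a school $h$ with $s_h<\kappa_h$. Then $A=\{g:\kappa'_g<\kappa_g\}$ contains $h$, and its schools are full at $\kappa$. By Lemma~\ref{lem:compare}, their students still demand schools of $A$ at $\kappa'$. Together with $\theta$ they exceed the capacity of $A$, a contradiction.

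Conversely, suppose that $s_h\ge\kappa_h$, and let $\theta$ report $h$ as her only acceptable school. If she were unassigned, she would also be unassigned in the school-optimal matching. That matching would be stable in the original market, with a cutoff above $s_h$ at $h$. This contradicts the maximality of $\kappa$. So she gets $h$, and by strategyproofness she does at least as well when truthful.

For the second item, let $p_g=r_g+\varepsilon$ for all schools $g$. For small $\varepsilon>0$, every student demands her student-optimal assignment at $p$. If $p_h<\kappa^+_h$, Lemma~\ref{lem:compare} shows that the demand at $p$ for $\{g:p_g<\kappa^+_g\}$ exceeds its original capacity. Hence $\kappa^+_h\le r_h$.

It remains to prove $\kappa^+_h\ge r_h$ when $r_h>0$. Add a seat at $h$, and make $h$ unacceptable to the students whose score there is below $r_h$. Let $\nu$ be stable in this market. If $h$ is full, then $\nu$ is also stable for the true lists, so $\kappa_h^+\ge r_h$.

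Otherwise, let $p$ equal $\kappa(\nu)$, except that $p_h=r_h$. With the true lists, demand at $p$ is given by $\nu$, so it respects the original capacities. Run student-proposing DA with these capacities, and consider the first time a school $g$ rejects a student who can afford it at $p$. Such a time exists, since $h$ rejects the score $r_h$. At that time $g$ has $C_g+1$ applicants who can afford it. They have only been rejected by schools that they cannot afford, so they all demand $g$ at $p$. This is a contradiction.
\end{proof}

\section{Ex-Ante Equivalence}
\label{sec:equiv}

We return to independent students who need not have the same law. Fix a matching $\mu$ whose set of full schools is $F$. Define two $F\times F$ matrices, which depend on $p$:
\[
M(h,g)=\sum_{i\in\mu(h)}J_i(h,g)\prod_{j\in\mu(h)\setminus\{i\}}D_{jh},
\qquad
M^*(h,g)=\sum_{i\in\mu(h)}J_i(g,h)\prod_{j\in\mu(h)\setminus\{i\}}D_{jh}.
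\]
Let $W=\prod_{i:\,\mu(i)\notin F}D_{i,\mu(i)}$. The next theorem says that changing the proposing side transposes each student's Jacobian.

\begin{theorem}
\label{thm:det}
In every independent market,
\begin{align*}
\P[\text{school-proposing DA outputs }\mu]&=\int_{\Omega_F}W\det M\dd p,\\
\P[\text{student-proposing DA outputs }\mu]&=\int_{\Omega_F}W\det M^*\dd p.
\end{align*}
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:cycles}, \eqref{eq:ie} and \eqref{eq:det}, it suffices to show that, for every permutation $\sigma$ of $F$,
\begin{align*}
\P[\mu\text{ is stable and }\sigma\subseteq a_\mu]&=\int_{\Omega_F}W\prod_{h\in F}|M(h,\sigma(h))|\dd p,\\
\P[\mu\text{ is stable and }\sigma^{-1}\subseteq b_\mu]&=\int_{\Omega_F}W\prod_{h\in F}|M^*(h,\sigma(h))|\dd p.
\end{align*}
The first line is Lemma~\ref{lem:pin}, summed over the marginal students and over all $a\supseteq\sigma$.

For the second, split the event according to students $i_h\in\mu(h)$, where $i_h$ is the marginal student of $h$ if $\sigma(h)=h$, and the runner-up of $\sigma(h)$ otherwise. Set $p_{\sigma(h)}=s_{i_h,\sigma(h)}$, and $p=0$ outside $F$. The piece indexed by $(i_h)$ is the event that, at $p$:
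\begin{itemize}
\item student $i_h$ demands $h$, if $\sigma(h)=h$;
\item student $i_h$ demands $\sigma(h)$ with fallback $h$, if $\sigma(h)\ne h$;
\item every other student $i$ demands $\mu(i)$.
\end{itemize}
Indeed, these conditions say that everybody can afford her own assignment, and that nobody can afford an option that she desires, with one exception for each moved $h$. The exception is $i_h$, who desires $\sigma(h)$ and sits exactly at its cutoff. As there are no ties, this is equivalent to stability with the stated marginal students and runners-up.

The students $i_h$ are distinct, so we can condition on $p$ as in Lemma~\ref{lem:pin}. Student $i_h$ contributes $|J_{i_h}(\sigma(h),h)|$, and any other student $i$ contributes $D_{i,\mu(i)}$. Summing over $(i_h)$ gives the second line.
\end{proof}

For $N$ students and $N$ one-seat schools with uniform preferences, both integrals are $\int\det J$. In that case $D$ is a bijection from $(0,1)^N$ to the open simplex, by the uniqueness theorem of \cite{AL}. The integrals are thus the volume $1/N!$, a simplification asked for in \cite{Mauras}.

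\begin{theorem}
\label{thm:slutsky}
If all students of an independent market are symmetric, the two procedures have the same output distribution, for any capacities. This domain is maximal: any student who is not symmetric can be joined by symmetric students so that, with unit capacities, the output distributions differ.
\end{theorem}

\begin{proof}
If all students are symmetric, then $M=M^*$ almost everywhere, and Theorem~\ref{thm:det} applies.

Suppose that student $0$ is not symmetric. Choose schools $h,g$ such that $\Delta=\alpha_0(h,g)-\alpha_0(g,h)$ is not almost everywhere zero on $\Omega_\Sc$. Add the following students, all with independent exponential scores.
\begin{itemize}
\item Student $1$ accepts only $h$ and $g$, in uniform order, and her scores have rate $1$. Both of her switching rates between $h$ and $g$ equal $\frac12e^{-p_h-p_g}$.
\item For each school $k\ne h,g$, one student accepts only $k$, with a score of rate $1$.
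\item For each school $k$, one further student accepts only $k$, with a score of rate $t_k>0$.
\end{itemize}
All of them are symmetric. Let $\mu$ assign $0$ to $h$, $1$ to $g$, and the second group to their schools, leaving the third group unassigned. In both $M$ and $M^*$, the only nonzero entry of a row $k\ne h,g$ is $e^{-p_k}$, on the diagonal. The two probabilities of Theorem~\ref{thm:det} therefore differ by
\[
\frac12\int_{\Omega_\Sc}\Delta(p)\prod_{k\in\Sc}e^{-p_k}\big(1-e^{-t_kp_k}\big)\dd p .
\]
Suppose that this vanishes for all $t$. Differentiating once in each $t_k$ shows that $\Delta(p)\prod_kp_ke^{-p_k}$ has zero Laplace transform. Then $\Delta=0$ almost everywhere, a contradiction.
\end{proof}

By Lemma~\ref{lem:split}, ex-ante equivalence holds whenever surpluses are split uniformly. The surpluses can themselves be random and arbitrarily correlated, since we can condition on them, provided that they are independent of the shares $\xi_{ih}$. A Gamma variable of shape $2$ splits into two independent exponentials with equal means. The theorem of \cite{Mauras} is thus the case of unit capacities and independent Gamma surpluses of shape $2$.

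\section{Size of the Core}
\label{sec:core}

Arguments for small cores often follow a chain of rejections and bound the probability that it returns to its starting school \cite{IM,KP}. The continuum has a Markov version of this chain. At $p\in\Omega_F$, the \emph{rejection chain} moves from $h\in F$ to $g$ with probability $\alpha(h,g)/J(h,h)$, and stops when it leaves $F$. Let $Q$ be its transition matrix on $F$. Let $\rho_h$ be its probability of returning to $h$, with $\rho_h=0$ for $h\notin F$. Then $J_F=\operatorname{diag}(J(h,h))\,(I-Q)$.

We call $\eta$ \emph{transient} if, on every $\Omega_F$, the chain stops almost surely at almost every $p$ where it is defined. This holds, for example, if the scores have a positive density on $[0,1]^\Sc$ given the list. In that case a marginal student has a positive chance of affording no other school of $F$.

\subsection{Markets of any size}

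\begin{theorem}
\label{thm:core}
Consider a sampled market with $\eta$ transient. Let $Z_h$ be the number of students who attend $h$ in some stable matching, but not in the school-optimal one. With $Q$ and $\rho_h$ evaluated at $p(G)$,
\[
\E[\text{number of stable matchings}]=\E\Big[\frac1{\det(I-Q)}\Big],
\qquad
\E[Z_h]=\E\Big[\frac{\rho_h}{1-\rho_h}\Big].
\]
\end{theorem}

\begin{proof}
Sum Lemma~\ref{lem:density} over all pointer maps. The expected number of stable matchings is
\[
\sum_F\int_{\Omega_F}w_F(D)\prod_{h\in F}J(h,h)\dd p .
\]
By transience, $\det J_F>0$ almost everywhere that the product is positive. Dividing by the density \eqref{eq:law} of $p(G)$ gives the first formula.

We claim that $Z_h$ counts the stable matchings $\mu$ for which $a_\mu$ has exactly one cycle, and this cycle contains $h$. Let $i$ be counted by $Z_h$. By Lemma~\ref{lem:compare}, among the stable matchings that assign $i$ to $h$ there is one, $\mu$, with the largest cutoffs. It is not school-optimal, so $a_\mu$ has a cycle. By maximality every cycle moves $i$. So the cycle is unique, it contains $h$, and $i$ is marginal at $h$.

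Conversely, suppose that the only cycle of $a_\mu$ contains $h$, and let $i$ be marginal at $h$. By Lemma~\ref{lem:cycles}, $i$ cannot afford $h$ in any stable matching above $\mu$. So $i$ is counted by $Z_h$, and $\mu$ is the largest stable matching that assigns her to $h$. This proves the claim.

By \eqref{eq:tree}, the pointer maps with no cycle avoiding $h$ have total weight $J(h,h)\det J_{F\setminus\{h\}}$. Subtracting the acyclic ones leaves
\[
J(h,h)\det J_{F\setminus\{h\}}-\det J_F=\det J_F\cdot\big((I-Q)^{-1}(h,h)-1\big)=\det J_F\cdot\frac{\rho_h}{1-\rho_h}.
\]
Lemma~\ref{lem:density} and \eqref{eq:law} now give the second formula.
\end{proof}

\subsection{Markets with large schools}

When schools grow, the whole lattice has a limit, given by Wilson's cycle popping \cite{Wilson}. Give each $h\in F$ an infinite stack of independent pointers, each distributed as one step of the rejection chain from $h$. Whenever the top pointers contain a cycle, we may \emph{pop} it by removing its pointers. Wilson proved that, if the chain stops almost surely, then popping almost surely ends, and the pointers removed do not depend on the order. Record a state by the numbers $k\in\mathbb N^F$ of pointers removed. Let $\mathcal L(Q)$ be the set of reachable states, ordered by coordinates.

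\begin{theorem}
\label{thm:limit}
Fix $\Sc$ and a probability $\eta$ under which, given the list, the scores have a continuous positive density on $[0,1]^\Sc$. Take $n$ independent students of law $\eta$, and capacities with $C/n\to c\in(0,\infty)^\Sc$. Suppose that $p^*$ is the only vector that clears $c$, and that $D_h(p^*)<c_h$ whenever $p^*_h=0$. Let $Q$ be the rejection matrix at $p^*$.

Then the lattice of stable matchings, ordered by students' preferences and taken up to isomorphism, converges in law to $\mathcal L(Q)$. The number $N_n$ of students with more than one stable assignment satisfies
\[
\E\big[z^{N_n}\big]\longrightarrow\frac{\det(I-Q)}{\det(I-zQ)}\qquad(0\le z\le1).
\]
In particular, the stable matching is unique with probability tending to $\det(I-Q)$.
\end{theorem}

\begin{proof}
Let $F$ be the support of $p^*$. Since $c_h>0$, we have $p^*_h<1$. On $(0,1)^F$, each of the functions $D_g$ and $\alpha(h,g)$ is continuous, and is either positive or identically zero. For $h\in F$ we have $D_h(p^*)>0$, so some list of positive probability ranks $h$ above all options outside $F$. A student with this list and low scores on $F\setminus\{h\}$ has her fallback outside $F$. So the chain is defined at $p^*$, and it stops almost surely.

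Let $\mu$ be the school-optimal matching, with cutoffs $p$. Demand regions are finite unions of boxes. By the multivariate Glivenko--Cantelli theorem, realized demand divided by $n$ converges uniformly to $D$. Hence every limit point of $p$ clears $c$, and $p\to p^*$. Also, $(D_g(p^*)+o(1))n$ students are assigned to each option $g$, and the set of full schools is eventually $F$.

For $h\in F$, the \emph{queue} of $h$ lists the students who desire $h$, by decreasing score. Condition on $\mu$, $p$, $a_\mu$ and the identities of the marginal students. By Lemma~\ref{lem:pin}, the types are then independent. Take a non-marginal student assigned to $g$, and fix $0\le x<y$. She desires $h$ and has $n(p_h-s_h)\in(x,y]$ with probability
\[
\frac{(y-x)\,\big(\alpha(h,g;p^*)+o(1)\big)}{n\,D_g(p^*)} .
\]
She is within $y/n$ of two cutoffs of $F$ with probability $O(n^{-2})$. Each of the $|F|$ marginal students is within $y/n$ of another cutoff of $F$ with probability $O(n^{-1})$.

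By the Poisson limit theorem, the rescaled scores for the pairs $(h,g)$ converge to independent Poisson processes of rates $\alpha(h,g;p^*)$. Thus, for any fixed $K$, the first $K$ students of the queues are all distinct with probability tending to $1$. Their assignments converge in law to the first $K$ pointers of the stacks.

Suppose that these students are distinct, and that popping their assignments ends after fewer than $K$ pops in every stack. The probability of this tends to $1$ as $n$ and then $K$ grow. For a reachable state $k$, let $\mu_k$ move the first $k_h$ students of each queue to $h$. These moves only improve assignments, and student $k_h+1$ of the queue has not moved. So she is the runner-up of $h$ in $\mu_k$. By induction and Lemma~\ref{lem:cycles}, the matching $\mu_k$ is stable and $b_{\mu_k}$ consists of the top pointers in state $k$. The same lemma shows that every stable matching is reached from $\mu$ through such cycles. The cutoff of $h$ in $\mu_k$ is a strictly decreasing function of $k_h$. So $k\mapsto\mu_k$ is an order isomorphism, and $N_n$ is the total number of popped pointers.

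The generating function of this number is known \cite{Marchal}, and we recall the argument. Call a family of finite stacks \emph{erasable} if popping can empty it. Its weight is the product of $Q$ over its pointers. It is the family of popped pointers exactly when the stacks begin with it and the next pointers are acyclic. By \eqref{eq:tree}, this has probability equal to its weight times $\det(I-Q)$. So the weights sum to $1/\det(I-Q)$. Replacing $Q$ by $zQ$ multiplies each weight by $z$ per pointer, and makes the sum $1/\det(I-zQ)$. The formula follows.
\end{proof}

For example, take ten equal schools, uniform complete lists, independent uniform scores, and twice as many students as seats. All continuum cutoffs equal $p=2^{-1/10}$, and the chain stops at each step with probability $\varepsilon=20p^9(1-p)$. As the schools grow, the stable matching is unique with limiting probability $\varepsilon\,(1+(1-\varepsilon)/9)^9\approx0.948$.

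\section{Future work}

For a fixed number $n<S$ of students, formula \eqref{eq:law} still gives the exact law of the cutoffs, with the weight \eqref{eq:multi} in place of $w_F$. We have not represented that law by random capacities. For student-proposing DA, Theorem~\ref{thm:det} gives the law of the whole matching, but Theorem~\ref{thm:main} describes the highest rejected scores only one school at a time. A simple description of their joint law would be useful.

Theorem~\ref{thm:limit} keeps the number of schools fixed. With many small schools, one student can be near the front of several queues. Theorem~\ref{thm:core} still gives the expected size of the core, but its distribution remains open.

Finally, the proof uses little about DA beyond the fact that its outcome is described by cutoffs at which options are substitutes. It is natural to ask which other mechanisms, such as top trading cycles, also coincide with their continuum versions once the supply is made random.

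\end{document}
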